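\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Dy}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Lagrangian States and Random Waves]{All Transverse Lagrangian States Become Random Waves on Analytic Manifolds of Negative Curvature}
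\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Schr\"odinger evolution of monochromatic Lagrangian (WKB) states on a closed real-analytic manifold of negative curvature, in any dimension. We prove that every smooth state transverse to the stable direction converges locally, at long times, to Berry's random wave. Ingremeau and Rivera (\emph{J. \'Ec. polytech. Math.} 2022) obtained this limit for a residual set of phases, whose wave vectors are rationally independent. We make no genericity assumption. Independence is replaced by a martingale property, which we derive from localized linear combinations of Busemann functions, and the quadratic variation is controlled by refined decoupling.
\end{abstract}

\maketitle

\section{Introduction and Main Results}\label{sec:intro}

A \emph{Lagrangian state} is a wave with a smooth amplitude and a single rapidly oscillating phase. Under a chaotic dynamics its wave front stretches and returns to each point many times, so that locally the state becomes a sum of many plane waves. Berry's heuristics \cite{Berry,BerryBalazs} predict that such a sum behaves like an isotropic Gaussian field. For eigenfunctions of negatively curved manifolds the same prediction is the \emph{random wave conjecture}, formulated in terms of local limits in \cite{ABL,Ingremeau}.

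Schubert \cite{Schubert} proved that Lagrangian states equidistribute under one explicit condition, transversality to the stable direction. Ingremeau and Rivera \cite{IR} proved convergence to Berry's field under a second condition, the rational independence of the wave vectors. They showed that it holds for a residual set of phases, which does not decide the matter for any given state. This leaves the problem of whether transversality alone forces Gaussian behavior. Theorem \ref{thm:main} shows that it does on every real-analytic manifold of negative curvature (Remark \ref{rmk:biblio} compares the statements in detail).

Our proof allows the wave vectors to satisfy integer relations. We show instead that the phases of the waves are invariant in law under a large group of shifts, described by Busemann functions, and that this group is rich enough for a martingale central limit theorem to apply.

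\subsection*{Notation}
$M$ is a closed connected Riemannian manifold of dimension $d\geq2$, with a real-analytic metric whose sectional curvatures lie in $[-k_2^2,-k_1^2]$, $0<k_1\leq k_2$. We write $X$ for its universal cover, $D(x,z)=d_x(z)$ for the distance on $X$, and $\Phi^t$ for the geodesic flow on unit vectors. The uniform probability measure on a unit sphere is $\sigma$. For $\xi\in S_xX$ we put
\begin{equation*}
\gamma_\xi(s)=\exp_x(-s\xi),\qquad b_\xi(z)=\lim_{s\to\infty}\big(D(z,\gamma_\xi(s))-s\big).
\end{equation*}
Thus $b_\xi$ is the \emph{Busemann function} with $b_\xi(x)=0$ and $\nabla b_\xi(x)=\xi$. The symbols $C,c$ denote positive constants, and $A\lesssim B$ means $A\leq CB$. These constants never depend on the asymptotic parameters $h,t,s,R,\rho$.

\subsection{Lagrangian States}
A \emph{monochromatic Lagrangian state} and its evolution are
\begin{equation*}
u_h=a\,e^{i\phi/h},\qquad u_{h,t}=e^{ith\Delta/2}u_h,\qquad 0<h<1,
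\end{equation*}
where $\Omega\subset M$ is open, $\phi\in C^\infty(\Omega)$ is real with $|\nabla\phi|=1$, and $a\in C^\infty_c(\Omega)$. The state is \emph{transverse} if
\begin{equation}\label{eq:transverse}
\big(\Hess\phi+\Hess b_{-\nabla\phi(z)}\big)(z)\ \text{ is non-degenerate on }\nabla\phi(z)^\perp,\qquad z\in\supp a.
\end{equation}
Equivalently, the graph of $\nabla\phi$ is transverse to the stable bundle of $\Phi^t$, as in \cite{Schubert,IR}. The condition holds whenever $\Hess\phi\geq0$, for example for outgoing spherical waves.

\subsection{Local Limits}
Let $\U\subset M$ be a non-empty open set with a smooth orthonormal frame, which identifies $T_xM$ with $\R^d$ for $x\in\U$. At the scale of the wavelength, the state seen from $x$ is
\begin{equation*}
u_{h,t,x}(y)=u_{h,t}(\exp_x(hy)),\qquad y\in\R^d.
\end{equation*}
Choosing $x$ uniformly in $\U$ makes this a random element of $C^\infty(\R^d,\C)$, with the topology of locally uniform convergence of all derivatives. \emph{Berry's random wave} is the centered complex Gaussian field $\Psi$ with
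\begin{equation*}
\E\big[\Psi(y)\overline{\Psi(y')}\big]=\int_{S^{d-1}}e^{i\xi\cdot(y-y')}d\sigma(\xi),\qquad \E\big[\Psi(y)\Psi(y')\big]=0.
\end{equation*}

\subsection{Convergence to the Random Wave}
We can now state our result.

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected real-analytic Riemannian manifold of negative sectional curvature and dimension $d\geq2$. Let $u_h=ae^{i\phi/h}$ be \textbf{any} transverse monochromatic Lagrangian state, and set $\kappa^2=\norm{a}_{L^2}^2/\vol(M)$. Then, for every $\U$ as above and every bounded continuous $F:C^\infty(\R^d,\C)\to\R$,
\begin{equation*}
\lim_{t\to\infty}\ \limsup_{h\to0}\ \left|\frac1{\vol(\U)}\int_\U F(u_{h,t,x})\,dx-\E\big[F(\kappa\Psi)\big]\right|=0.
\end{equation*}
\end{theorem}

The phase and the amplitude are only assumed smooth, and there is no pinching condition on the curvature. We use a $\limsup$ because, when resonances are present, the law at a fixed time may oscillate with $h$.

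\begin{remark}\label{rmk:biblio}
Theorem \ref{thm:main} relates to earlier work as follows.
\begin{itemize}
\item (Equidistribution) \cite{Schubert} treats all transverse states, up to logarithmic times. It identifies the semiclassical measure, which corresponds to the covariance of the limit but does not determine its law.
\item (Generic phases) \cite{IR} proves the Gaussian limit, with the same order of limits, for a residual set of phases. It allows smooth metrics, polychromatic states and shrinking sampling sets.
\item (Random perturbations) \cite{IV} obtains a Gaussian limit after adding a small random term to the Laplacian.
\item (Flat tori) The use of a random base point to produce random phases goes back to Bourgain \cite{Bourgain}, see also \cite{BW}. There, arithmetic controls the relations between wave vectors.
\end{itemize}
We do not treat metrics that are only smooth. Analyticity enters in an essential way through Lemma \ref{lem:independence}, and nowhere else.
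\end{remark}

Section \ref{sec:busemann} contains the results on Busemann functions. Section \ref{sec:waves} proves a concentration estimate for arbitrary sums of plane waves with well spread frequencies. The two are combined in Section \ref{sec:limit} to prove Theorem \ref{thm:main}.

\section{Busemann Functions}\label{sec:busemann}

We use the standard comparison estimates on $X$. Geodesics issuing from a point diverge at a rate between $e^{k_1s}$ and $e^{k_2s}$. In particular, two of them which are at bounded distance at time $s$ make an angle $O(e^{-k_1s})$. The next lemma is a form of the classical analyticity of invariant manifolds, and we include a proof.

\begin{lemma}\label{lem:distance}
There are $r_0,C>0$ such that, whenever $D(x,z)\geq1$, the differential of $D$, written in normal coordinates at $x$ and $z$, extends holomorphically to the complex ball of radius $r_0$ and is bounded there by $C$. The same holds for the differential of any Busemann function, in normal coordinates at any point.
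\end{lemma}

\begin{proof}
Cut the segment from $z$ to $x$ into $n$ equal pieces of length in $[1,2)$. Let $w_0,w_n\in\R^d$ be normal coordinates at the endpoints. At the $i$-th interior cut point, let $w_i\in\R^{d-1}$ be normal coordinates on the geodesic disc orthogonal to the segment. Put $L(w)=\sum_iD(w_i,w_{i+1})$. Since $M$ is compact, each summand has a bounded holomorphic extension to a fixed ball.

The Hessian $H$ of $L$ at $0$ in the interior variables is the index form on broken Jacobi fields. It is block tridiagonal, and $c\leq H\leq C$ because the curvature is at most $-k_1^2$. In the series $H^{-1}=C^{-1}\sum_j(1-H/C)^j$, the $j$-th term has bandwidth $j$ and $\ell^2$ norm at most $(1-c/C)^j$. Hence $H^{-1}$ is bounded on $\ell^\infty$, uniformly in $n$.

The implicit function theorem in $\ell^\infty$ now gives a critical point $(w_i)_{0<i<n}$ of $L$, which is a bounded holomorphic function of $(w_0,w_n)$ on a fixed ball. For real endpoints the corresponding broken geodesic has no corners, so it is the segment joining them. The differential of $D$ is therefore given by those of the first and last summands, which proves the first claim. The second follows from Montel's theorem.
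\end{proof}

So all derivatives of positive order of $D$ on $\{D\geq1\}$, and of the $b_\xi$, are uniformly bounded. By interpolation, a bound $O(\eps)$ on the gradient of a difference of such functions improves to $O(\eps^{1/2})$ in every $C^j$ norm on a smaller ball. In particular, the derivatives of $b_\xi$ depend continuously on $\xi$.

Fix $x\in X$ and let $\mathcal L_x$ be the space of real linear differential operators without constant term, evaluated at $x$. We define
\begin{equation*}
V_x=\text{the closure in $C(S_xX,\R)$ of }\{\xi\mapsto\Lambda b_\xi:\ \Lambda\in\mathcal L_x\}.
\end{equation*}

\begin{lemma}\label{lem:independence}
\emph{(i)} Busemann functions centered at distinct points at infinity are linearly independent modulo constants on every non-empty open set.

\emph{(ii)} For every compactly supported real measure $\lambda$ on $X$, the function $\xi\mapsto\int b_\xi\,d\lambda$ belongs to $V_x$.
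\end{lemma}

\begin{proof}
(i) If $\sum m_jb_j$ is constant on an open set, it is constant on $X$ by analyticity. Along a ray $\gamma$, the ratio $b_j(\gamma(s))/s$ tends to $-1$ if $\gamma$ ends at the center of $b_j$, and to $1$ otherwise. A ray ending at none of the centers gives $\sum m_j=0$, and a ray ending at the $i$-th center then gives $m_i=0$.

(ii) Let $\nu$ be a measure on $S_xX$ which annihilates $V_x$. The function $\int b_\xi\,d\nu(\xi)$ is analytic by Lemma \ref{lem:distance} and vanishes to infinite order at $x$, so it is zero. Thus $\nu$ annihilates $\xi\mapsto\int b_\xi\,d\lambda$, and the Hahn--Banach theorem concludes.
\end{proof}

\subsection{Busemann Functions and Random Phases}
We explain informally why $V_x$ is relevant. At a large time, $u_{h,t}$ is a finite sum of waves $a_ze^{i\phi_z/h}$. As $h\to0$, the phases $\phi_z(x)/h$ at a random point equidistribute, subject to the integer relations $\sum m_z\nabla\phi_z=0$ that hold on sets of positive measure. Each relation is a closed polygon formed by the wave vectors, and we have little control over long ones.

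However, a relation which holds on a set of positive measure holds to infinite order at almost every point of that set. The law of the phases is therefore unchanged if we add $\Lambda\phi_z$ to the phase of each wave, with $\Lambda\in\mathcal L_x$. For large $t$ the function $\phi_z$ is close to the Busemann function with the same gradient $\xi$. In the limit we may thus multiply the wave of direction $\xi$ by $e^{i\beta(\xi)}$, for any $\beta\in V_x$. That invariance under enough multipliers can force Gaussianity is the idea behind the theorem of Foia\c{s} and Str\u{a}til\u{a} \cite{FS}.

If $V_x$ contained all continuous functions, we could rotate groups of waves independently. This already fails on complex hyperbolic manifolds, where $V_x$ consists of boundary values of pluriharmonic functions. We prove a weaker property, which is sufficient.

\subsection{Localized combinations}
Seen from far away in one direction, the Busemann functions of all other directions lie very close to a space of bounded dimension.

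\begin{lemma}\label{lem:width}
Let $K,K'\subset S_xX$ be disjoint compact sets and let $n\geq1$. There are $N$ and $r_1\in(0,1)$ with the following property. For all large $s$ and all $\zeta\in K'$, let $B$ be the closed ball of radius $r_1$ about $\gamma_\zeta(s)$. Then there is a subspace $W\subset C(B)$ of dimension at most $N$, containing the constants, such that
\begin{equation*}
\dist_{C(B)}(b_\xi,W)\lesssim e^{-nk_1s/4},\qquad \xi\in K.
\end{equation*}
\end{lemma}

\begin{proof}
Put $o=\gamma_\zeta(s/2)$ and $\eps=e^{-k_1s/4}$. Let $w\in\R^{d-1}$ be normal coordinates on a small geodesic disc $\Sigma$ orthogonal to $\gamma_\zeta$ at $o$. Since $K$ and $K'$ are separated, the rays from points near $o$ to the center of $b_\xi$, $\xi\in K$, pass within bounded distance of $x$. So $|\nabla b_\xi-\nabla d_x|\lesssim\eps^2$ near $o$. The restriction $e_\xi$ of $b_\xi-d_x$ to $\Sigma$, normalized by $e_\xi(0)=0$, is then $O(\eps)$ in every $C^j$ norm.

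For $z\in B$ let $G_z(w)=d_x(w)+D(w,z)$. If $\Sigma$ and $r_1$ are small, Lemma \ref{lem:distance} shows that $G_z$ has a uniformly positive definite Hessian. Moreover $\nabla G_z(0)=O(\eps)$. Hence, for $e$ small in $C^2$, the function $G_z+e$ has a unique minimum point, and it lies within $O(\eps+|\nabla e(0)|)$ of $0$. Call the minimum value $m(e,z)$.

At the minimum point for $e=e_\xi$, the unit vectors $\nabla b_\xi$ and $-\nabla d_z$ have the same projection on $\Sigma$, and both are close to $\nabla d_x$. They are therefore equal, and $z$ lies on the gradient line of $b_\xi$ through that point. It follows that $b_\xi(z)-m(e_\xi,z)$ does not depend on $z\in B$.

Let $P_\xi$ be the Taylor polynomial of $e_\xi$ of degree $n$. Both minimum points are $O(\eps)$, so $|m(e_\xi,z)-m(P_\xi,z)|\lesssim\eps^n$. By the implicit function theorem, $m(P,z)$ is a smooth function of the coefficients of $P$ near $P=0$, with uniformly bounded derivatives. The coefficients of $P_\xi$ are $O(\eps)$. We can thus take for $W$ the span of the constants and of the derivatives $\partial_P^jm(0,\cdot)$ with $|j|<n$.
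\end{proof}

\begin{proposition}\label{prop:bump}
Let $K\subset S_xX$ be compact, and let $H\in L^2(\sigma)$ satisfy
\begin{equation}\label{eq:bump}
\big\|(1-e^{i\beta})H\big\|_{L^2(\sigma)}\leq C\sup_K|\beta|\qquad\text{for all }\beta\in V_x.
\end{equation}
Then $H=0$ almost everywhere outside $K$.
\end{proposition}

\begin{proof}
Otherwise $|H|\geq c$ on a compact set $E$ of positive measure disjoint from $K$. By the Lebesgue density theorem, there is $E'\subset E$ of positive measure such that $\sigma(E\cap B(\xi,r))\gtrsim r^{d-1}$ for $\xi\in E'$ and $r\leq1$. Fix $n$ with $nk_1/2>k_2(d-1)$, and take $N,r_1$ from Lemma \ref{lem:width} with $K'=E$.

Let $M(s)$ be the largest number of $\xi\in E'$ for which the points $\gamma_\xi(s)$ are at mutual distances at least $1$. The directions with $\gamma_\xi(s)$ in a given unit ball form a set of diameter $O(e^{-k_1s})$, so $M(s)\gtrsim e^{k_1s}$. Fix $L$ with $e^{k_1L}>N$. Then $M(s+L)>NM(s)$ along a sequence $s\to\infty$. For these $s$, the pigeonhole principle gives $\zeta,\xi_0,\dots,\xi_N\in E'$ with
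\begin{equation*}
D(\gamma_{\xi_i}(s),\gamma_\zeta(s))\leq1,\qquad D(\gamma_{\xi_i}(s+L),\gamma_{\xi_j}(s+L))\geq1\quad(i\neq j).
\end{equation*}

After applying deck transformations and passing to a subsequence, $\gamma_\zeta(s)$ converges and the geodesics $\gamma_{\xi_i}(s+\cdot)$ converge to $N+1$ complete geodesics. The distance between two of these at equal times is convex, tends to $0$ at $-\infty$, and is at least $1$ at time $L$. So their forward endpoints are distinct. By Lemma \ref{lem:independence}(i), the functions $b_{\xi_0},\dots,b_{\xi_N}$ are linearly independent modulo constants on the ball $B$ of Lemma \ref{lem:width}, uniformly for large $s$ in the subsequence. Since $\dim W\leq N$, one of them, say $b_{\xi_0}$, is at distance at least $c_1>0$ from $W$, with $c_1$ independent of $s$.

Choose a measure $\lambda$ on $B$ of total variation $1$ which annihilates $W$ and has $\int b_{\xi_0}d\lambda\geq c_1$. Put $\beta(\xi)=\int b_\xi\,d\lambda$. Then $\beta\in V_x$ by Lemma \ref{lem:independence}(ii), and
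\begin{equation*}
\sup_K|\beta|\lesssim e^{-nk_1s/4}.
\end{equation*}
Also $|\beta|\leq1$, because $b_\xi$ is $1$-Lipschitz and $\lambda$ annihilates constants.

If $|\xi-\xi_0|\leq\delta e^{-k_2s}$, the unit vectors $\gamma_\xi'(s)$ and $\gamma_{\xi_0}'(s)$ are $O(\delta)$ apart. For a small fixed $\delta$, uniform continuity shows that $b_\xi-b_{\xi_0}$ oscillates by at most $c_1/2$ on $B$, so $\beta(\xi)\geq c_1/2$. The square of the left side of \eqref{eq:bump} is therefore $\gtrsim e^{-k_2(d-1)s}$, while the square of the right side is $\lesssim e^{-nk_1s/2}$. This contradicts the choice of $n$ as $s\to\infty$.
\end{proof}

\section{Sums of Plane Waves}\label{sec:waves}

In this section
\begin{equation*}
f(y)=\sum_\xi c_\xi e^{i\xi\cdot y},\qquad \mu=\sum_\xi|c_\xi|^2\delta_\xi,
\end{equation*}
are finite sums over distinct points $\xi\in S^{d-1}$. For an almost periodic function $G$, we denote by $\norm{G}_p^p$ the mean value of $|G|^p$ on $\R^d$. This is the $L^p$ norm on the Bohr compactification, so Parseval's identity and Riesz--Thorin interpolation apply. For dyadic $s\leq1$, let $\Dy_s$ be the family of half-open dyadic cubes of side $s$ which meet $S^{d-1}$. For $\theta\in\Dy_s$ we fix $\xi_\theta\in\theta\cap S^{d-1}$, and we let $f_\theta$ be the part of $f$ with frequencies in $\theta$.

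Given $A\geq1$ and a dyadic $\rho<1$, we call $f$ \emph{$(A,\rho)$-diffuse} if its frequencies are $\rho^A$-separated and
\begin{equation*}
\mu(B(\xi,r))\leq Ar^{d-1}\qquad\text{for all }\xi\in S^{d-1},\ r\geq\rho.
\end{equation*}
The condition does not involve the arguments of the coefficients.

\begin{proposition}\label{prop:concentration}
There are $q>1$ and $\alpha,s_0,C>0$, depending only on $A$ and $d$, such that for every $(A,\rho)$-diffuse $f$ and all dyadic $s\in[\rho,s_0]$,
\begin{equation*}
\Big\|\sum_{\theta\in\Dy_s}(\re f_\theta)^2-\tfrac12\mu(S^{d-1})\Big\|_q+\Big\|\max_{\theta\in\Dy_s}|f_\theta|^2\Big\|_q\leq Cs^{\alpha/2}.
\end{equation*}
\end{proposition}

Throughout, $2<p<2+2/d$, $q=p/2$ and $\alpha=1-1/q$. The proof plays a loss of order $(p-2)^2$ in the exponent against a gain of order $p-2$.

\subsection{A square function estimate}
Put $p_c=2(d+1)/(d-1)$. A \emph{wave packet} at scale $R$ is a function $f_T$ with Fourier support in the $O(R^{-1})$-neighborhood of an $O(R^{-1/2})$-cap of $S^{d-1}$, which decays rapidly outside $R^\delta T$. Here $T$ is a box from the dual tiling by $R^{1/2}\times\dots\times R^{1/2}\times R$ boxes, and $\delta>0$ is small.

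\begin{lemma}[Refined decoupling]\cite[Theorem 4.2]{GIOW}\label{lem:giow}
Let $\eps>0$, and let $\delta$ be small in terms of $\eps$. Consider wave packets $f_T$ with comparable $L^{p_c}(\R^d)$ norms, whose boxes lie in a ball of radius $O(R^{1+\delta})$. Let $Y$ be a union of $R^{1/2}$-cubes, each meeting at most $m$ of the boxes $R^\delta T$. Then
\begin{equation*}
\int_Y\Big|\sum_Tf_T\Big|^{p_c}\lesssim R^\eps m^{p_c/2-1}\sum_T\int_{\R^d}|f_T|^{p_c}.
\end{equation*}
\end{lemma}

For $\theta\in\Dy_s$, let $A_\theta$ be the linear map which multiplies $\xi_\theta^\perp$ by $s$ and $\xi_\theta$ by $s^2$. Let $w_\theta$ be the probability density proportional to $(1+|A_\theta y|)^{-2d}$, and set
\begin{equation*}
J_\theta=w_\theta*|f_\theta|^2,\qquad J_sf=\sum_{\theta\in\Dy_s}J_\theta.
\end{equation*}
Inequality \eqref{eq:weighted} below is a weighted form of Lemma \ref{lem:giow}, close to those in \cite{CIW}.

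\begin{lemma}\label{lem:square}
For every $f$ we have $\norm{f}_p^2\leq C_p\,s^{-C_d(p-2)^2}\norm{J_sf}_q$.
\end{lemma}

\begin{proof}
Assume $f\neq0$. Write $J=J_sf$ and $R=s^{-2}$, and let $B$ be a ball of radius $R$. The frequency support of $f_\theta$ and the form of $w_\theta$ give
\begin{equation}\label{eq:constancy}
|f_\theta|^2\lesssim J_\theta,\qquad J_\theta(y+y')\leq(1+|A_\theta y'|)^{2d}J_\theta(y).
\end{equation}
So $J$ is constant up to a bounded factor on $R^{1/2}$-cubes, and $\sup_{2B}J\lesssim R^d\inf_{2B}J$. The $f_\theta$ are almost orthogonal for a Schwartz weight adapted to such a cube, and hence
\begin{equation}\label{eq:localL2}
\int_B|f|^2J^{q-1}\lesssim\int_{2B}J^q.
\end{equation}
We claim that, for every $\eps>0$,
\begin{equation}\label{eq:weighted}
\int_B|f|^{p_c}J^{1-p_c/2}\lesssim R^\eps\int_{2B}J.
\end{equation}

Write $f_\theta=\sum_Tf_T$ with $f_T=\psi_Tf_\theta$. Here $(\psi_T)$ is a Schwartz partition of unity adapted to the tiling dual to $\theta$, with Fourier support in the dual box. Let $a_T=|T|^{-1/p_c}\norm{f_T}_{L^{p_c}(\R^d)}$. Bernstein's inequality and \eqref{eq:constancy} give $\sup|f_T|^2\lesssim a_T^2\lesssim\inf_TJ_\theta$.

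Discard the packets with $R^\delta T\cap B=\emptyset$ and those with $a_T^2\leq R^{-10d}\inf_{2B}J$. Their sum is $O(J^{1/2})$ on $B$, which is acceptable in \eqref{eq:weighted}. The other packets fall into $O(\log R)$ classes, on each of which $a_T$ is comparable to a number $a$. Fix a class, with $N$ elements. For dyadic $m$, let $Y$ be the union of the $R^{1/2}$-cubes meeting $B$ which meet between $m$ and $2m$ of its boxes $R^\delta T$. By \eqref{eq:constancy},
\begin{equation*}
ma^2\lesssim R^{C\delta}\inf_YJ,\qquad Na^2|T|\lesssim R^{C\delta}\int_{2B}J.
\end{equation*}
Lemma \ref{lem:giow} bounds the integral over $Y$ of the $p_c$-th power of the sum of the class by $CR^\eps(ma^2)^{p_c/2-1}Na^2|T|$. On cubes meeting none of its boxes, that sum is $O(J^{1/2})$. Summing over $m$ and over the classes, and adjusting $\eps$ and $\delta$, gives \eqref{eq:weighted}.

Multiplying \eqref{eq:weighted} by $\sup_{2B}J^{q-1}$ and taking $\eps=q-1$, we get
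\begin{equation*}
\int_B|f|^{p_c}J^{q-p_c/2}\lesssim R^{(d+1)(q-1)}\int_{2B}J^q.
\end{equation*}
With $\vartheta=(p-2)/(p_c-2)$ we have $|f|^p=(|f|^{p_c}J^{q-p_c/2})^\vartheta(|f|^2J^{q-1})^{1-\vartheta}$. H\"older's inequality and \eqref{eq:localL2} then yield $\int_B|f|^p\lesssim R^{(d+1)(q-1)\vartheta}\int_{2B}J^q$. It remains to average over the center of $B$.
\end{proof}

\subsection{Concentration of the intensity}
Let $f$ be $(A,\rho)$-diffuse, and define
\begin{equation*}
K(r)=\max_{Q\in\Dy_r}r^{1-d}\norm{f_Q}_p^2.
\end{equation*}
The next lemma uses the orthogonality of high frequencies of square functions, as in the high--low method \cite{GMW}.

\begin{lemma}\label{lem:highlow}
Let $\rho\leq s\leq r\leq1$ be dyadic and let $Q\in\Dy_r$. For $\theta\in\Dy_s$ let $\nu_\theta$ be a probability measure on $\R^d$, and put $G=\sum_{\theta\subset Q}\nu_\theta*|f_\theta|^2$. Then, summing over dyadic $\ell$,
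\begin{equation*}
\norm{G-\mu(Q)}_q\lesssim r^{d-1-\alpha}\Big(\sum_{\rho\leq\ell\leq s}\ell^\alpha K(\ell)+\log(1/\rho)\,\rho^\alpha K(\rho)\Big).
\end{equation*}
\end{lemma}

\begin{proof}
The mean of $G$ is $\mu(Q)$, and its non-zero frequencies have modulus between $\rho^A$ and $\sqrt d\,s$. Let $P_\lambda$ be a smooth Littlewood--Paley projection to $\lambda/2\leq|v|\leq2\lambda$, with dyadic $\lambda$ in this range, and put $\ell=\min(s,\max(\lambda,\rho))$. For $\tau\in\Dy_\ell$ with $\tau\subset\theta\subset Q$, let
\begin{equation*}
g_\tau=\nu_\theta*\sum_{\tau'}f_\tau\overline{f_{\tau'}},
\end{equation*}
where $\tau'\in\Dy_\ell$ ranges over the $O(1)$ cubes in $\theta$ within distance $2\lambda$ of $\tau$. Then $P_\lambda G=\sum_\tau P_\lambda g_\tau$ and $\norm{g_\tau}_q\lesssim\ell^{d-1}K(\ell)$.

A frequency $v=\xi-\xi'$ of $P_\lambda g_\tau$ satisfies $v\cdot\xi=|v|^2/2$, so $|v\cdot\xi_\tau|\lesssim\ell\lambda$. Thus $P_\lambda g_\tau=M_\tau g_\tau$, where the multiplier $M_\tau$ is $P_\lambda$ composed with a smooth cutoff to $|v\cdot\xi_\tau|\lesssim\ell\lambda$. Its kernel is bounded in $L^1$. A given $v$ lies in the support of $M_\tau$ only if $\xi_\tau$ is within $O(\ell)$ of $v^\perp$, which happens for $O((r/\ell)^{d-2})$ cubes $\tau\subset Q$.

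The operator $(g_\tau)\mapsto\sum M_\tau g_\tau$ therefore has norm $O(1)$ from $\ell^1L^1$ to $L^1$, and norm $O((r/\ell)^{(d-2)/2})$ from $\ell^2L^2$ to $L^2$. There are $O((r/\ell)^{d-1})$ cubes $\tau$, so interpolation gives
\begin{equation*}
\norm{P_\lambda G}_q\lesssim(r/\ell)^{(d-2)\alpha+(d-1)/q}\,\ell^{d-1}K(\ell)=r^{d-1-\alpha}\ell^\alpha K(\ell).
\end{equation*}
We sum over $\lambda$. The value $\ell=\rho$ occurs $O(\log(1/\rho))$ times, and every other value $O(1)$ times.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:concentration}]
Fix $p$ so close to $2$ that $C_d(p-2)^2\leq\alpha/(16A)$. Apply Lemma \ref{lem:square} to $f_Q$ at a scale comparable to $\rho^A$, at which every cube contains at most one frequency. The square function is then the constant $\mu(Q)$, and we obtain
\begin{equation}\label{eq:initial}
K(r)\lesssim\rho^{-\alpha/16},\qquad\rho\leq r\leq1.
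\end{equation}

Let $K_*$ be the maximum of $r^{\alpha/4}K(r)$ over dyadic $r\in[\rho,s_0]$. For $r\leq\rho^{1/4}$, \eqref{eq:initial} gives $r^{\alpha/4}K(r)\lesssim1$. For $\rho^{1/4}<r\leq s_0$ we apply Lemmas \ref{lem:square} and \ref{lem:highlow} to $f_Q$ with $s=r^4$. Since $\log(1/\rho)\rho^{3\alpha/4}\lesssim s^{\alpha/2}$, we find
\begin{equation*}
K(r)\lesssim r^{-\alpha/4}\big(1+r^{-\alpha}s^{\alpha/2}K_*\big)=r^{-\alpha/4}\big(1+r^\alpha K_*\big).
\end{equation*}
Hence $K_*\leq C+Cs_0^\alpha K_*$ with $C$ independent of $s_0$, and $K_*\lesssim1$ once $s_0$ is small.

Now let $\rho\leq s\leq s_0$. Lemma \ref{lem:highlow}, with $r=1$ and $\nu_\theta=\delta_0$, gives
\begin{equation*}
\Big\|\sum_\theta|f_\theta|^2-\mu(S^{d-1})\Big\|_q\lesssim s^{\alpha/2}.
\end{equation*}
The bound on $K(s)$ also gives
\begin{equation*}
\Big(\sum_\theta\norm{f_\theta}_p^p\Big)^{1/q}\lesssim s^{(d-1)\alpha-\alpha/4}\leq s^{\alpha/2},
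\end{equation*}
which bounds $\norm{\max_\theta|f_\theta|^2}_q$. It bounds $\|\sum_\theta f_\theta^2\|_q$ as well, by the interpolation used in Lemma \ref{lem:highlow}, because the frequency sets $\theta+\theta$ have bounded overlap. We conclude with the identity $2(\re f_\theta)^2=|f_\theta|^2+\re f_\theta^2$.
\end{proof}

\section{The Gaussian Limit}\label{sec:limit}

\subsection{Branches of the evolved state}
Let $E_t(z)\in M$ be the base point of $\Phi^t(\nabla\phi(z))$. Suppose that $E_t$ is a local diffeomorphism near $\supp a$, and put $Z_t(x)=E_t^{-1}(x)\cap\supp a$. The WKB method (see \cite[Section 3.2]{IR}) gives, for fixed $t$,
\begin{equation}\label{eq:wkb}
u_{h,t}(x)=\sum_{z\in Z_t(x)}a_z(x)e^{i\phi_z(x)/h}+O(h).
\end{equation}
The error remains $O(h)$ after any number of derivatives $h\nabla$. The \emph{branches} $a_z,\phi_z$ are smooth near $x$, and
\begin{equation*}
\xi_z:=\nabla\phi_z(x)=\Phi^t(\nabla\phi(z)),\qquad|a_z(x)|^2=|a(z)|^2/|\det dE_t(z)|.
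\end{equation*}
We set $\mu_{t,x}=\sum_z|a_z(x)|^2\delta_{\xi_z}$, a measure on $S_xM$. Estimates of the following kind appear in \cite{Schubert,IR}; we prove the form we need.

\begin{proposition}\label{prop:branches}
There are $t_0,A$ such that $E_t$ is a local diffeomorphism near $\supp a$ for $t\geq t_0$, and the following hold uniformly in $x\in M$.
\begin{itemize}
\item[(i)] The sum $\sum_za_z(x)e^{i\xi_z\cdot y}$ is $(A,\rho_t)$-diffuse, with $\rho_t$ comparable to $e^{-k_1t}$.
\item[(ii)] For every $\Lambda\in\mathcal L_x$, $\max_z|\Lambda\phi_z-\Lambda b_{\xi_z}|\to0$ as $t\to\infty$.
\item[(iii)] $\mu_{t,x}\to\kappa^2\sigma$ weakly as $t\to\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
Lift $a$, $\phi$ and $x$ to $X$. Then $Z_t(x)$ becomes the set of $z\in\supp a$ on the sphere $S(x,t)$ with $\nabla\phi(z)=-\nabla d_x(z)$. Let $H_z$ be the restriction of $\Hess(\phi+d_x)(z)$ to $\nabla\phi(z)^\perp$. It differs from the form in \eqref{eq:transverse} by $o(1)$ as $t\to\infty$, so its inverse is uniformly bounded for $t\geq t_0$.

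Let $\Theta(x,z)$ be the Jacobian of the map $\xi\mapsto\gamma_\xi(t)$ from $S_xX$ to $S(x,t)$. It is symmetric in $x$ and $z$. Along the segment from $z$ to $x$, consider the normal Jacobi tensors $Y,N$ with $Y(0)=1$, $Y'(0)=\Hess\phi$, $N(t)=0$ and $N'(t)=-1$. Their Wronskian is constant, which gives $Y(t)=N(0)^{\mathsf T}H_z$. Hence
\begin{equation}\label{eq:jacobian}
|\det dE_t(z)|=\Theta(x,z)\,|\det H_z|,
\end{equation}
and $E_t$ is a local diffeomorphism. Moreover $\log\Theta$ is uniformly Lipschitz on $\{D\geq1\}$. Indeed, its radial derivative is $\Delta d_x$, which is bounded and Lipschitz by Lemma \ref{lem:distance}, and radial projection from $S(x,t)$ to $S(x,s)$, $1\leq s\leq t$, contracts lengths by $O(e^{-k_1(t-s)})$.

(i) The form $H_z$ is the Hessian of $\phi|_{S(x,t)}$ at its critical point $z$. The points of $Z_t(x)$ are therefore $2\delta$-separated, for a fixed $\delta>0$. The sets
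\begin{equation*}
O_z=\{\xi\in S_xX:\ D(\gamma_\xi(t),z)<\delta\}
\end{equation*}
are disjoint. Each contains a ball of radius $ce^{-k_2t}$ about $\xi_z$, has diameter $O(e^{-k_1t})$, and has measure comparable to $1/\Theta(x,z)$. By \eqref{eq:jacobian}, $|a_z(x)|^2\lesssim\sigma(O_z)$, and (i) follows. We also get $\sum_z1/\Theta(x,z)\lesssim1$.

(ii) The form $H_z$ is also the Hessian of $d_x$ on the level set $\Sigma$ of $\phi$ through $z$. By Lemma \ref{lem:distance} and the implicit function theorem, for $x'$ in a ball of fixed radius about $x$, the function $d_{x'}|_\Sigma$ has a critical point $z(x')$ near $z$, with uniformly bounded derivatives in $x'$. The gradient lines of $\phi$ are geodesics normal to $\Sigma$, so $\nabla\phi_z(x')=\nabla d_{z(x')}(x')$. This field has uniformly bounded derivatives, and it is within $O(e^{-k_1t})$ of $\nabla b_{\xi_z}$. Interpolation gives (ii).

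(iii) For $\chi\in C(SM)$, a change of variables gives
\begin{equation*}
\int_M\mu_{t,x}(\chi)\,dx=\int_\Omega|a(z)|^2\chi(\Phi^t\nabla\phi(z))\,dz\ \longrightarrow\ \kappa^2\int_M\int_{S_xM}\chi\,d\sigma\,dx.
\end{equation*}
The limit is the classical equidistribution behind \cite[Theorem 1]{Schubert}. It follows from mixing: by transversality and absolute continuity of the stable foliation, spreading the initial measure along local stable leaves gives a measure which is absolutely continuous with respect to Liouville measure.

It remains to see that $x\mapsto\mu_{t,x}(\chi)$ is Lipschitz, uniformly in $t$, when $\chi\in C^1(SM)$. The preimage of $x'$ on the branch $z$ is reached from $z(x')$ by following $\nabla\phi$ for time $D(x',z(x'))-t$, so it has bounded derivative in $x'$. By \eqref{eq:jacobian}, the gradient of $|a_z|^2\chi(\nabla\phi_z)$ is $O(1/\Theta(x,z))$, and these bounds have a bounded sum.
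\end{proof}

\subsection{Random phases and martingales}
For $t\geq t_0$, $x\in\U$ and $\omega\in(\R/2\pi\mathbb Z)^{Z_t(x)}$, put
\begin{equation*}
f_{x,\omega}(y)=\sum_{z\in Z_t(x)}a_z(x)e^{i\omega_z}e^{i\xi_z\cdot y}.
\end{equation*}
Let $\T_x$ be the closure in this torus of the subgroup $\{(\Lambda\phi_z)_z:\Lambda\in\mathcal L_x\}$. Let $P_{t,x,\omega}$ be the law of $f_{x,\omega+w}$, with $w$ distributed according to Haar measure on $\T_x$. First order operators $\Lambda$ act as translations in $y$, so this law is stationary.

\begin{lemma}\label{lem:averaging}
Fix $t\geq t_0$ and put $\omega_h(x)=(\phi_z(x)/h)_z$. For bounded continuous $F$,
\begin{equation*}
\int_\U\big(F(u_{h,t,x})-P_{t,x,\omega_h(x)}(F)\big)\,dx\longrightarrow0\qquad(h\to0).
\end{equation*}
\end{lemma}

\begin{proof}
By \eqref{eq:wkb} and Taylor's formula, we may replace $u_{h,t,x}$ by $f_{x,\omega_h(x)}$. It is enough to integrate over a small compact subset of $\U$ on which a fixed finite family of branches is defined; branches with zero amplitude have no effect. There we approximate $F(f_{x,\omega})$ uniformly by finite sums of terms $G_m(x)e^{im\cdot\omega}$, with $G_m$ continuous.

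Put $S_m=\sum_zm_z\phi_z$. Averaging over $\T_x$ leaves such a term unchanged if $\nabla S_m$ vanishes to infinite order at $x$, and annihilates it otherwise. The term thus contributes $\int_{\U_m}G_me^{iS_m/h}dx$ to the difference, where $\U_m$ is the set on which $\nabla S_m$ does not vanish to infinite order. A smooth function vanishes to infinite order at almost every point of its zero set, so $\nabla S_m\neq0$ almost everywhere on $\U_m$. The integral tends to zero by the Riemann--Lebesgue lemma.
\end{proof}

We use the following martingale central limit theorem.

\begin{lemma}\cite[Theorem 2.3]{McLeish}\label{lem:mcleish}
Let $(X_{n,j})$ be a real martingale difference array. If $\max_j|X_{n,j}|\to0$ in $L^2$ and $\sum_jX_{n,j}^2\to v$ in probability, with $v>0$ constant, then $\sum_jX_{n,j}$ converges in law to $N(0,v)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
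By Lemma \ref{lem:averaging} and dominated convergence, it suffices to prove the following. For fixed $x\in\U$, any $t_k\to\infty$ and any phases $\omega^k$, the laws $P_{t_k,x,\omega^k}$ converge to the law of $\kappa\Psi$. We may assume $\kappa>0$, and we may pass to subsequences.

\emph{Step 1: a limit process.} For $g:S^{d-1}\to\C$ put
\begin{equation*}
\mathcal Z_k(g)=\sum_zg(\xi_z)a_z(x)e^{i(\omega^k_z+w_z)},
\end{equation*}
so that our field is $y\mapsto\mathcal Z_k(e^{i\xi\cdot y})$. The $\xi_z$ are distinct and $\T_x$ contains the translations, so $\E|\mathcal Z_k(g)|^2=\mu_{t_k,x}(|g|^2)$. In particular all derivatives of the field are bounded in $L^2$, and its laws are tight by Sobolev embedding.

By Proposition \ref{prop:branches}(iii), $\E|\mathcal Z_k(g)|^2\to\kappa^2\norm{g}_{L^2(\sigma)}^2$ for Riemann integrable $g$. A diagonal argument over a countable dense family gives a subsequence and a process $(\mathcal Z(g))_{g\in L^2(\sigma)}$, linear in $g$, with $\E|\mathcal Z(g)|^2\leq\kappa^2\norm{g}^2_{L^2(\sigma)}$. The finite-dimensional laws of $\mathcal Z_k$ converge to those of $\mathcal Z$ on Riemann integrable functions. By the Cram\'er--Wold device, we only have to show that
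\begin{equation}\label{eq:goal}
\re\mathcal Z(g)\sim N\big(0,\tfrac12\kappa^2\norm{g}_{L^2(\sigma)}^2\big)\qquad\text{for continuous }g\neq0.
\end{equation}

\emph{Step 2: invariance.} For $\Lambda\in\mathcal L_x$, the shift $w_z\mapsto w_z+\Lambda\phi_z$ preserves Haar measure on $\T_x$. By Proposition \ref{prop:branches}(ii), it changes $\mathcal Z_k(g)$ into $\mathcal Z_k(e^{i\beta}g)+o(1)$ in $L^2$, where $\beta(\xi)=\Lambda b_\xi$. Passing to the limit and using $L^2$ continuity, we obtain
\begin{equation}\label{eq:invariance}
(\mathcal Z(e^{i\beta}g))_g\ \text{ has the same law as }\ (\mathcal Z(g))_g,\qquad\beta\in V_x.
\end{equation}

\emph{Step 3: the martingale property.} Let $g_1,\dots,g_n\in L^2(\sigma)$ be supported in a compact set $K$, and let $G:\C^n\to\R$ be bounded and Lipschitz. Write $G_\beta=G(\mathcal Z(e^{i\beta}g_1),\dots,\mathcal Z(e^{i\beta}g_n))$. There is $H\in L^2(\sigma)$ with $\E[\mathcal Z(g)G_0]=\int gH\,d\sigma$ for all $g$. By \eqref{eq:invariance},
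\begin{equation*}
\Big|\int g(1-e^{i\beta})H\,d\sigma\Big|=\Big|\E\big[\mathcal Z(e^{i\beta}g)(G_\beta-G_0)\big]\Big|\lesssim\norm{g}_{L^2(\sigma)}\sup_K|\beta|
\end{equation*}
for all $\beta\in V_x$ and $g\in L^2(\sigma)$. This is \eqref{eq:bump}, so $H=0$ outside $K$ by Proposition \ref{prop:bump}. As $G$ was arbitrary,
\begin{equation}\label{eq:martingale}
\E\big[\mathcal Z(g)\,\big|\,\mathcal Z(g_1),\dots,\mathcal Z(g_n)\big]=0\qquad\text{whenever $g$ vanishes on }K.
\end{equation}

\emph{Step 4: the central limit theorem.} Fix a continuous $g\neq0$ and a small dyadic $s$. In the interior of each $\theta\in\Dy_s$ choose a closed cube $\theta'$, in such a way that the union $U_s$ of these cubes has $\sigma(U_s)\geq1-s$. By \eqref{eq:martingale}, the variables $X_\theta=\re\mathcal Z(g\mathbf 1_{\theta'})$ are martingale differences in any order.

For every $w$, the sum of plane waves with coefficients $(g\mathbf 1_{U_s})(\xi_z)a_z(x)e^{i(\omega^k_z+w_z)}$ is $(A',\rho_{t_k})$-diffuse by Proposition \ref{prop:branches}(i), with $A'$ depending only on $A$ and $g$. We apply Proposition \ref{prop:concentration} to it and integrate in $w$. By stationarity, mean values in $y$ become expectations. Letting $k\to\infty$, Fatou's lemma gives
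\begin{equation*}
\Big\|\sum_\theta X_\theta^2-\tfrac12\kappa^2\norm{g\mathbf 1_{U_s}}_{L^2(\sigma)}^2\Big\|_{L^q}+\Big\|\max_\theta X_\theta^2\Big\|_{L^q}\lesssim s^{\alpha/2}.
\end{equation*}
By Lemma \ref{lem:mcleish}, $\sum_\theta X_\theta$ converges in law to $N(0,\frac12\kappa^2\norm{g}_{L^2(\sigma)}^2)$ as $s\to0$. On the other hand, $\sum_\theta X_\theta=\re\mathcal Z(g\mathbf 1_{U_s})$ converges to $\re\mathcal Z(g)$ in $L^2$. This proves \eqref{eq:goal} and the theorem.
\end{proof}

\end{document}
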